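\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\tr{\operatorname{tr}}
\def\Ric{\operatorname{Ric}}
\def\kod{\operatorname{kod}}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\wt{\widetilde}
\def\la{\langle}
\def\ra{\rangle}
\def\p{\partial}
\def\e{\varepsilon}
\def\a{\alpha}
\def\b{\beta}
\def\CC{\mathbb{C}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\K{K\"ahler }

\begin{document}

\title[Non-positive mixed curvature]
{The structure of K\"ahler manifolds with non-positive mixed curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study compact \K manifolds carrying a Hermitian metric of non-positive
mixed curvature. For holomorphic sectional curvature, we prove that the
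canonical bundle is semi-ample, that a finite cover is a flat torus bundle
over a manifold with ample canonical bundle, and that the metric is locally a
product. No case of the abundance conjecture is assumed. This settles a
conjecture of Heier-Lu-Wong-Zheng. For general mixed curvature, we obtain the
same bundle structure when the canonical bundle is numerically semi-ample,
which is automatic by a recently announced theorem. Without using that
theorem, we show that the canonical bundle is ample if the mixed curvature is
negative at one point.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a compact connected \K manifold and let $h$ be a Hermitian metric
on $M$, which need not be K\"ahler. Write $R$ for its Chern curvature and
$\Ric$ for its first Chern-Ricci form. The mixed curvature of Chu-Lee-Tam
\cite{CLT} is
\begin{equation}
\mathcal{C}_{\a,\b}(X)=\a\Ric(X,\bar X)+\b|X|_h^{-2}R(X,\bar X,X,\bar X),
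\qquad 0\ne X\in T^{1,0}M.
\end{equation}
Up to scaling, $\mathcal C_{0,1}$ is the holomorphic sectional curvature $H$.
The cases $\mathcal C_{1,1}$ and $\mathcal C_{k-1,n-k}$ arise from the
curvatures $\Ric^+$ and $\Ric_k$ of Ni \cite{Ni1,Ni2}. Our subject is the
condition
\begin{equation}\label{e-main}
\mathcal{C}_{\a,\b}(X)+\ddb\phi(X,\bar X)\le\lambda|X|_h^2,
\end{equation}
where $\a\ge0$ and $\b>0$ are constants, $\phi$ is a smooth function and
$\lambda\le0$ is a continuous function.

When $h$ is K\"ahler, the main theorem of \cite{CLT} says that \eqref{e-main}
makes $K_M$ nef, that $K_M$ is ample if $\lambda<0$, and that $K_M$ is big if
$\lambda$ is negative somewhere. For $\lambda\equiv0$ it gives nefness only.
Our aim is to determine the manifold in this borderline case, and to allow
arbitrary Hermitian metrics.

By a \emph{flat torus bundle} over a compact complex manifold $N$ we mean a
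quotient $(T\times\wt N)/\pi_1(N)$, where $\wt N$ is the universal cover and
$\pi_1(N)$ acts on the compact complex torus $T$ by translations. Either $T$
or $N$ may be a point.

\begin{thm}\label{t-main}
Let $M^n$ be a compact \K manifold and let $h$ be a Hermitian metric on $M$
satisfying \eqref{e-main}.
\begin{enumerate}
\item[{\bf(a)}] $K_M$ is nef. Denote its numerical dimension by $\nu$.
\item[{\bf(b)}] Suppose $\a=0$. Then $K_M$ is semi-ample, and a finite \'etale
cover of $M$ is a flat torus bundle over a projective manifold $N^\nu$ with
$K_N$ ample. Moreover, the universal cover of $(M,e^{-\phi/\b}h)$ is
holomorphically isometric to the product of the Euclidean space $\CC^{n-\nu}$
and a Hermitian manifold $(\wt N,h_N)$.
\item[{\bf(c)}] Suppose $\a>0$ and $K_M$ is numerically semi-ample. Then a
finite \'etale cover of $M$ is again a flat torus bundle over a projective
manifold $N^\nu$ with $K_N$ ample.
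\item[{\bf(d)}] Suppose $\lambda$ is negative at some point. Then $K_M$ is
ample.
\end{enumerate}
\end{thm}

Here $\nu$ is the largest integer with $c_1(K_M)^\nu\ne0$ in real cohomology.
We call $K_M$ \emph{numerically semi-ample} if its real first Chern class is
that of a semi-ample $\mathbb Q$-line bundle. This is a weak form of
abundance. The main theorem of the recent preprint \cite{OAI2}, taken with
zero boundary and trivial nef summand, reads:
\begin{equation}\label{e-abundance}
\text{\it on a compact \K manifold, a nef $K_M$ is numerically semi-ample.}
\end{equation}
Together with {\bf(a)}, it removes the extra hypothesis from {\bf(c)}.
Conversely, every flat torus bundle over a manifold with ample canonical
bundle satisfies \eqref{e-main} for large $\a/\b$. The result is a
classification, up to finite covers, of the compact \K manifolds of
non-positive mixed curvature (Corollary \ref{c-class}). We keep the hypothesis
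visible in {\bf(c)} because we have not checked the proof in \cite{OAI2}, and
our own method yields abundance only for $\a=0$. The proof of Theorem
\ref{t-main} does not use \eqref{e-abundance}.

Part {\bf(b)} is the principal result. For \K metrics of non-positive
\emph{bisectional} curvature, such a statement was conjectured by Yau. It was
proved by Wu-Zheng \cite{WZ} for real analytic metrics and by Liu \cite{Liu}
in general. For \K metrics with $H\le0$, Heier-Lu-Wong-Zheng \cite{HLWZ}
obtained it when $M$ is projective, assuming the abundance conjecture; a proof
of the latter for projective varieties has been announced in \cite{OAI1}. They
conjectured that on any compact \K manifold with $H\le0$, the Kodaira
dimension is the maximal codimension of the kernel of the curvature tensor.
This follows from {\bf(b)}, see Corollary \ref{c-HLWZ}. For Hermitian metrics
with $H\le0$, Tang \cite{Tang} proved that $K_M$ is nef, and Qin-Tian
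\cite{QT} proved that $h$ is flat if $H\equiv0$. We know of no earlier
structure theorem for Hermitian metrics with $H\le 0$, or for $\a>0$, even
assuming abundance.

Parts {\bf(a)} and {\bf(d)} are closer to existing work. For \K metrics and
$\mathcal C_{0,1}$ they are due to Wu-Yau \cite{WY1,WY2}, Tosatti-Yang
\cite{TY} and Diverio-Trapani \cite{DT}. For \K metrics with quasi-negative
$\mathcal C_{\a,\b}$, S. Zhang \cite{Zhang} improved the bigness in \cite{CLT}
to ampleness. For Hermitian metrics and $\a=0$, part {\bf(d)} is a recent
theorem of Wan \cite{Wan}. Our proofs of {\bf(a)} and {\bf(d)} adapt those of
Tang, Zhang and Wan.

To prove {\bf(b)} we use the twisted K\"ahler-Einstein equation
\begin{equation}\label{e-intro}
\omega=\chi-t\Ric(\omega),\qquad t\to\infty,
\end{equation}
which appears in \cite{Rub,LT,WY1}, and the integrated Chern-Lu identity of
Qin-Tian and Wan. For a fixed \K form $\chi$, the identity bounds the energy
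of the difference of the connections of $\omega$ and $h$ by $O(1/t)$. Since
$\omega$ has size $t$, this just fails to give rigidity. The new step is to
let $\chi$ almost minimize a suitable functional, which improves the bound to
$o(1/t)$. The \emph{inverse} metrics $\omega^{-1}$ then converge to a parallel
tensor, and its image is the flat factor.

Section \ref{s-prelim} contains the curvature identities and the proof of
{\bf(a)}. In Section \ref{s-parallel} we construct the parallel tensor, and in
Section \ref{s-split} we deduce {\bf(b)}. Sections \ref{s-alpha} and
\ref{s-quasi} treat {\bf(c)} and {\bf(d)}. Applications are collected in
Section \ref{s-appl}.

\section{On the curvature of Hermitian metrics}\label{s-prelim}

Dividing \eqref{e-main} by $\b$, we assume from now on that $\b=1$. We
identify a real form $\sqrt{-1}\theta_{i\bar j}dz^i\wedge d\bar z^j$ with the
Hermitian form $\theta_{i\bar j}$. We put $\kappa=2\pi c_1(K_M)=[-\Ric]$ and
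\[
\Gamma^p_{ik}=h^{p\bar q}\p_ih_{k\bar q},\qquad
R_{i\bar jk\bar l}=-h_{p\bar l}\,\p_{\bar j}\Gamma^p_{ik},\qquad
R(X)=R(X,\bar X,X,\bar X).
\]
The following conformal invariance was observed in \cite{CLT}.

\begin{lma}\label{l-conf}
Assume \eqref{e-main}, and let $\theta=-\Ric(h)+\ddb u$ be any smooth
representative of $\kappa$. Then the curvature of $\hat h=e^{-\a u-\phi}h$
satisfies
\[
\hat R(X)\le|X|^2_{\hat h}\left(\a\theta(X,\bar X)+\lambda|X|_h^2\right).
\]
\end{lma}
\begin{proof}
If $\hat h=e^{-w}h$, then
$|X|_{\hat h}^{-2}\hat R(X)=|X|_h^{-2}R(X)+\ddb w(X,\bar X)$.
\end{proof}

We need two facts about a compact \K manifold $N$.
\begin{enumerate}
\item[(F1)] If $K_N$ is not nef, then it has negative degree on some rational
curve. This combines Ou \cite[Theorem 1.1]{Ou} with Cao-H\"oring
\cite[Theorem 1.3]{CH}.
\item[(F2)] If $K_N$ is nef, has positive top self-intersection and has
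positive degree on every rational curve, then it is ample. Indeed, $K_N$ is
big \cite{DP}, so $N$ is projective by Moishezon's theorem. The base point
free theorem gives a birational morphism to the canonical model, whose
exceptional locus is covered by contracted rational curves \cite{Kaw}.
\end{enumerate}

\begin{lma}\label{l-rational}
Under \eqref{e-main}, every non-constant holomorphic map $f:\mathbb P^1\to M$
satisfies $\a\deg f^*K_M\ge2$. In particular, $K_M$ has positive degree on
every rational curve.
\end{lma}
\begin{proof}
The image of $df$ lies in a line subbundle $L\subset f^*T^{1,0}M$ with
$\deg L\ge2$. Curvature decreases in subbundles, so by Lemma \ref{l-conf} the
metric induced on $L$ by $\hat h$ has curvature at most $\a f^*\theta$.
Integrate over $\mathbb P^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main} {\bf(a)}]
Combine Lemma \ref{l-rational} with (F1).
\end{proof}

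From now on we write $m=n-\nu$. The non-zero class $\kappa^\nu$ contains a
closed positive current, so $\kappa^\nu\cdot[\omega]^m>0$ for every \K form
$\omega$.

Let $D$ be the torsion-free connection on $T^{1,0}M$ with $D^{0,1}=\bar\p$ and
Christoffel symbols $\frac12(\Gamma^p_{ik}+\Gamma^p_{ki})$. In general it does
not preserve $h$. Define
\[
Q_{i\bar jk\bar l}=-\tfrac14\left(R_{i\bar jk\bar l}+R_{k\bar ji\bar l}
+R_{i\bar lk\bar j}+R_{k\bar li\bar j}\right),\qquad
Q(A,B)=Q_{i\bar jk\bar l}A^{i\bar j}B^{k\bar l}
\]
for Hermitian tensors $A,B$. If $A\ge0$ and $X$ is a complex Gaussian vector
with covariance $A$, then
$\mathbb E(X^i\bar X^jX^k\bar X^l)=A^{i\bar j}A^{k\bar l}+A^{i\bar l}A^{k\bar j}$.
This gives the averaging formula of Berger and Royden \cite{Roy} in the form
\begin{equation}\label{e-average}
2Q(A,A)=-\mathbb E\,R(X).
\end{equation}
Given a \K metric $g$, we set
\[
S^p_{ik}=\tfrac12(\Gamma^p_{ik}+\Gamma^p_{ki})-\Gamma(g)^p_{ik},\qquad
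|S|^2=g^{i\bar j}g^{k\bar l}h_{p\bar q}S^p_{ik}\overline{S^q_{jl}}.
\]
The next identity is due to Qin-Tian \cite{QT} and Wan
\cite[Proposition 3.3]{Wan}. We give a short proof.

\begin{lma}\label{l-identity}
For any Hermitian metric $h$ and any \K metric $g$ with \K form $\omega$,
\[
\int_M\left(|S|^2+Q(g^{-1},g^{-1})+\la\Ric(g),h\ra_g\right)\omega^n=0.
\]
\end{lma}
\begin{proof}
Let $\nabla$ be the connection of $g$ and let
$\sigma_i=g^{k\bar l}h_{p\bar l}S^p_{ik}$. Then
\[
g^{i\bar j}\nabla_{\bar j}\sigma_i=g^{i\bar j}g^{k\bar l}\left(
h_{p\bar q}S^p_{ik}\overline{(\Gamma-\Gamma(g))^q_{jl}}
-\tfrac12(R_{i\bar jk\bar l}+R_{k\bar ji\bar l})
-h_{p\bar l}\p_{\bar j}\Gamma(g)^p_{ik}\right).
\]
Since $S^p_{ik}$ is symmetric in $i,k$, the three terms are those of the
integrand. Apply the divergence theorem.
\end{proof}

\section{A parallel tensor under non-positive curvature}\label{s-parallel}

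We begin with a construction that needs only the nefness of $K_M$. Fix a \K
form $\omega_0$ such that $\Omega=\omega_0^n$ has mass one, and let
$\theta=-\Ric(\omega_0)$. For $s\ge0$, let $\cK_s$ be the set of \K forms in
the class $[\omega_0]+s\kappa$. The union $\cK=\bigcup_{s\ge0}\cK_s$ is
convex. The volume $V(s)=([\omega_0]+s\kappa)^n$ is a polynomial of degree
$\nu$ with non-negative coefficients.

Let $\chi\in\cK_s$ and $t>s$. By the theorem of Aubin \cite{Aub} and Yau
\cite{Yau}, there is a unique smooth function $f_t^\chi$ with
\[
\chi_t:=\chi+(t-s)(\theta+\ddb f^\chi_t)>0,\qquad
\chi_t^n=V(t)e^{f^\chi_t}\Omega.
\]
Then $\chi_t\in\cK_t$, the measure $\mu^\chi_t=e^{f^\chi_t}\Omega$ has mass
one, and
\begin{equation}\label{e-twisted}
(t-s)\Ric(\chi_t)=\chi-\chi_t.
\end{equation}
For $\chi=\omega_0$ and $s=0$ we simply write $\omega_t$, $f_t$, $\mu_t$. For
any $\chi\in\cK_s$ we have $[\chi]=[\omega_t]-(t-s)\kappa$, and hence
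\begin{equation}\label{e-trace}
\int_M\tr_{\omega_t}\chi\,d\mu_t=n-(t-s)\frac{V'(t)}{V(t)}\longrightarrow m
\qquad\text{as }t\to\infty.
\end{equation}

Choose $C_0>0$ with $\theta+\omega_0\le C_0\omega_0$. Let $\cP$ be the set of
$C_0\omega_0$-plurisubharmonic functions $f$ with $\int_Me^f\Omega=1$. It is
standard that $\cP$ is uniformly bounded above, bounded in $W^{1,1}$ and
compact in $L^1$; see \cite{GZ}. Note that $f^\chi_t\in\cP$ as soon as
$\chi\le(t-s)\omega_0$. We fix a sequence $\mathcal T$ of times tending to
infinity along which $f_t$ converges in $L^1$. Along $\mathcal T$, the
measures $\mu_t$ converge in total variation to a probability measure $\mu$.
The first observation is that this limit does not depend on the twisting form.

\begin{lma}\label{l-measure}
For each $\chi\in\cK_s$, we have $\mu^\chi_t\to\mu$ in total variation along
$\mathcal T$.
\end{lma}
\begin{proof}
In this proof constants may depend on $\chi$ and $s$, but not on $t$. Write
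$\chi=\omega_0+s\theta+\ddb u$. Then $\chi_t-\omega_t=\ddb G$, where
\[
G=u-sf_t+(t-s)(f_t^\chi-f_t).
\]
At a minimum point of $G$ we have $\chi_t\ge\omega_t$, and so
$f^\chi_t\ge f_t$. Since $f_t\le C$, it follows that $G\ge-C$ on $M$, that is,
$(t-s)(f_t-f_t^\chi)\le C-sf_t$. Therefore
\[
e^{f_t}-e^{f_t^\chi}\le e^{f_t}(f_t-f^\chi_t)
\le\frac{e^{f_t}(C-sf_t)}{t-s}\le\frac{C'}{t-s}.
\]
Both measures have mass one, so $\|\mu_t-\mu_t^\chi\|\le2C'/(t-s)$.
\end{proof}

For the rest of this section we assume that $h$ has $H\le0$. By
\eqref{e-average}, $Q(A,A)\ge0$ for all $A\ge0$. Lemma \ref{l-identity} and
\eqref{e-twisted} then give
$\int\la\omega_0,h\ra_{\omega_t}d\mu_t\le\int\tr_{\omega_t}h\,d\mu_t$. As $h$
and $\omega_0$ are uniformly equivalent, \eqref{e-trace} implies
\begin{equation}\label{e-L2}
\int_M(\tr_{\omega_t}\omega_0)^2\,d\mu_t\le C.
\end{equation}
The functional mentioned in the introduction is
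\[
E(\chi)=\int_M\tr_\chi h\,d\mu,\qquad E_0=\inf_{\cK}E\ge0.
\]

\begin{lma}\label{l-key}
Let $\chi\in\cK_s$, and let $S_t$ be the tensor $S$ of the metric $\chi_t$.
Then
\[
\limsup_{\mathcal T\ni t\to\infty}\
t\int_M\left(|S_t|^2+Q(\chi_t^{-1},\chi_t^{-1})\right)d\mu^\chi_t
\le E(\chi)-E_0.
\]
\end{lma}
\begin{proof}
Take a $\chi_t$-unitary frame in which $\chi$ is diagonal, with entries
$x_i>0$. Since $1-x\le x^{-1}-1$ for $x>0$,
\[
\la\chi_t-\chi,h\ra_{\chi_t}=\sum_i(1-x_i)h_{i\bar i}
\le\tr_\chi h-\tr_{\chi_t}h.
\]
By Lemma \ref{l-identity} and \eqref{e-twisted},
\[
(t-s)\int_M\left(|S_t|^2+Q(\chi_t^{-1},\chi_t^{-1})\right)d\mu^\chi_t
\le\int_M\tr_\chi h\,d\mu_t^\chi-\int_M\tr_{\chi_t}h\,d\mu^\chi_t.
\]
The first integral on the right tends to $E(\chi)$ by Lemma \ref{l-measure}.
For the second, fix $0<\delta<1$ and put
$\eta=(1-\delta)\chi_t+\delta\omega_0\in\cK$. Then
$\tr_{\chi_t}h\ge(1-\delta)\tr_\eta h$ and $\tr_\eta h\le C/\delta$. Since
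$E(\eta)\ge E_0$,
\[
\int_M\tr_{\chi_t}h\,d\mu^\chi_t
\ge(1-\delta)\left(E_0-C\delta^{-1}\|\mu_t^\chi-\mu\|\right).
\]
Let $t\to\infty$ and then $\delta\to0$.
\end{proof}

Apply the lemma to a minimizing sequence for $E$, choosing a sufficiently
large time for each member. We obtain $t_j\to\infty$ and metrics
$g_j\in\cK_{t_j}$ whose normalized volume forms are $e^{\psi_j}\Omega$ with
$\psi_j\in\cP$, and whose inverses $A_j=g_j^{-1}$ satisfy
\begin{equation}\label{e-small}
t_j\int_M\left(|S_j|^2+Q(A_j,A_j)\right)e^{\psi_j}\Omega\longrightarrow0.
\end{equation}
In what follows, all norms other than $|S_j|$ are taken with respect to $h$.
The integrals $\int(\tr_{g_j}\omega_0)e^{\psi_j}\Omega$ and
$\int(\tr_{\omega_0}g_j)\Omega$ are cohomological, and they give
\begin{equation}\label{e-mass}
\int_M|A_j|e^{\psi_j}\Omega\le C,\qquad\int_M(\tr_hg_j)\,\Omega\le Ct_j.
\end{equation}

\begin{prop}\label{p-parallel}
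A subsequence of $A_j$ converges almost everywhere to a smooth Hermitian
tensor $A\ge0$ with
\[
DA=0,\qquad Q(A,A)=0,\qquad Q(A,h^{-1})\le0.
\]
\end{prop}
\begin{proof}
For any \K metric $g$ we have $D_ig^{p\bar q}=S^p_{ik}g^{k\bar q}$, and the
$(0,1)$ derivatives are obtained by conjugation. In an $h$-unitary frame with
$g^{-1}=\operatorname{diag}(\tau_i)$, we have
$|D^{1,0}g^{-1}|^2=\sum\tau_k^2|S^p_{ik}|^2$ and
$|S|^2=\sum\tau_i\tau_k|S^p_{ik}|^2$. Hence
\begin{equation}\label{e-DA}
|DA_j|^2\le C|A_j|\,(\tr_hg_j)\,|S_j|^2.
\end{equation}
Because $D$ is not metric, a Hermitian tensor $B$ satisfies
$d|B|^2=2\la DB,B\ra+q(B)$, where $q$ is a fixed smooth quadratic form with
values in real $1$-forms. Put $B_j=(1+|A_j|^2)^{-1/2}A_j$, so that $|B_j|<1$.
Differentiating gives
\begin{equation}\label{e-DB}
DB_j+\tfrac12q(B_j)\otimes B_j=\mathcal E_j,\qquad
|\mathcal E_j|\le\frac{C|DA_j|}{(1+|A_j|^2)^{1/2}}.
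\end{equation}
By \eqref{e-small}--\eqref{e-DA} and the Cauchy-Schwarz inequality,
\[
\delta_j:=\int_M|\mathcal E_j|e^{\psi_j/2}\Omega
\le C\Big(\int_M|S_j|^2e^{\psi_j}\Omega\Big)^{1/2}
\Big(\int_M(\tr_hg_j)\Omega\Big)^{1/2}\longrightarrow0.
\]
The $\psi_j$ are bounded above and bounded in $W^{1,1}$, so
$e^{\psi_j/2}B_j$ is bounded in $W^{1,1}$. By Rellich's theorem, after passing
to a subsequence, both $\psi_j$ and $e^{\psi_j/2}B_j$ have finite limits
almost everywhere. Thus $B_j\to B$ almost everywhere for some $B$ with
$|B|\le1$. By \eqref{e-mass} and Fatou's lemma, $\liminf|A_j|<\infty$ almost
everywhere. Hence, almost everywhere, $|B|<1$ and
$A_j\to A:=(1-|B|^2)^{-1/2}B$.

To pass to the limit in \eqref{e-DB}, take a smooth function
$\zeta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on
$[-1,\infty)$. For $L>0$ put $\zeta_j=\zeta(\psi_j/L)$. Then
\[
\left\|D(\zeta_jB_j)+\tfrac12\zeta_j\,q(B_j)\otimes B_j\right\|_{L^1}
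\le e^L\delta_j+\frac CL\|d\psi_j\|_{L^1}\le e^L\delta_j+\frac{C}{L}.
\]
Letting $j\to\infty$ and then $L\to\infty$, we find
$DB=-\frac12q(B)\otimes B$ in the sense of distributions. Since $B$ is
bounded, it is Lipschitz, and then smooth by iteration. Moreover
\[
d(1-|B|^2)=-(1-|B|^2)\,q(B).
\]
This is a linear equation along every path, so $1-|B|^2$ vanishes nowhere.
Therefore $A$ is smooth, and the last two equations give $DA=0$.

By \eqref{e-small}, we may also assume that $t_jQ(A_j,A_j)\to0$ almost
everywhere. In particular $Q(A,A)=0$. By \eqref{e-mass} and Fatou's lemma, at
almost every point there is $c>0$ such that $A_j\ge ct_j^{-1}h^{-1}$ for
infinitely many $j$. For these $j$,
\[
\begin{split}
0&\le t_j\,Q\big(A_j-ct_j^{-1}h^{-1},A_j-ct_j^{-1}h^{-1}\big)\\
&=t_jQ(A_j,A_j)-2c\,Q(A_j,h^{-1})+O(t_j^{-1}).
\end{split}
\]
So $Q(A,h^{-1})\le0$ almost everywhere, and everywhere by continuity.
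\end{proof}

Let $F\subset T^{1,0}M$ be the image of $A$, and let $r\ge0$ be its rank. The
subbundle $F$ is $D$-parallel, hence holomorphic. The inverse of $A$ is a
Hermitian metric $g_F$ on $F$ whose Chern connection is $D|_F$.

\begin{lma}\label{l-flat}
The Hermitian bundle $(F,g_F)$ is flat.
\end{lma}
\begin{proof}
Since $Q(A,A)=0$ and $H\le0$, formula \eqref{e-average} shows that $R(X)=0$
for all $X\in F$. As in \cite[Lemma 2.1]{HLWZ}, averaging $R(X+zY)\le0$ over
small circles $|z|=\e$ gives $Q(X,\bar X,Y,\bar Y)\ge0$ for $X\in F$ and every
$Y$. These numbers must vanish because $Q(A,h^{-1})\le0$. By polarization,
$Q(Y,\bar Z,X,\bar X')=0$ whenever $X,X'\in F$.

Let $\Theta$ be the $(1,1)$ part of the curvature of $D$. The vector
$\Theta(Y,\bar Z)X$ is symmetric in $X,Y$, and lies in $F$ when $X$ does. The
vanishing just proved says that
\begin{equation}\label{e-Theta}
h(\Theta(Y,\bar Z)X,\bar X')+h(\Theta(Y,\bar X')X,\bar Z)=0
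\qquad(X,X'\in F).
\end{equation}
If $Z$ is $h$-orthogonal to $F$, the second term is zero, so
$\Theta(Y,\bar Z)|_F=0$. By the Hermitian symmetry of the curvature of $g_F$,
the same holds if $Y$ is $h$-orthogonal to $F$.

It remains to treat $Y,Z\in F$. Take a $g_F$-unitary frame $e_i$ of $F$ in
which $h$ is diagonal, with entries $x_i>0$. Put
$\Theta_{i\bar jk\bar l}=g_F(\Theta(e_i,\bar e_j)e_k,\bar e_l)$. This is
symmetric in $i,k$, and hence in $j,l$ by Hermitian symmetry. So
\eqref{e-Theta} becomes $(x_l+x_j)\Theta_{i\bar jk\bar l}=0$.
\end{proof}

\section{Splitting and the torus bundle}\label{s-split}

We continue to assume $H\le0$. Let $\Gamma=\pi_1(M)$ act on the universal
cover $\wt M$.

\begin{lma}\label{l-split}
$(\wt M,h)$ is holomorphically isometric to a product $\CC^r\times\wt N$, with
$F$ tangent to the Euclidean factor, and $\Gamma$ acts diagonally. Moreover,
$\wt N$ carries a $\Gamma$-invariant \K form $\omega_N$.
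\end{lma}
\begin{proof}
We may assume $r\ge1$. By Lemma \ref{l-flat}, $F$ has a $D$-parallel
$g_F$-unitary frame $X_1,\dots,X_r$ on $\wt M$. These vector fields are
holomorphic and bounded, and they commute since $D$ has no torsion. They
generate a holomorphic action $\Phi_z$, $z\in\CC^r$. There is a homomorphism
$\rho:\Gamma\to U(r)$ with $\gamma\Phi_z\gamma^{-1}=\Phi_{\rho(\gamma)z}$.

In local coordinates with $X_a=\p_a$ for $a\le r$, the equation $DX_a=0$ reads
\begin{equation}\label{e-Killing}
\p_ah_{k\bar l}+\p_kh_{a\bar l}=0\qquad(a\le r,\ \ k,l\le n).
\end{equation}
For $a,b\le r$ this gives $\p_a\p_bh_{k\bar l}=-\p_k\p_ah_{b\bar l}$. The left
side is symmetric in $a,b$, and the right side is skew by \eqref{e-Killing}.
So both vanish. For each $Y\in T^{1,0}\wt M$, the real function
$|d\Phi_zY|_h^2$ of $z$ therefore has the form
\begin{equation}\label{e-poly}
|d\Phi_zY|_h^2=|Y|_h^2+\operatorname{Re}(\ell_az^a)+c_{a\bar b}z^a\bar z^b,
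\end{equation}
and $(c_{a\bar b})\ge0$ because the function is positive.

Let $\omega_h$ be the fundamental form of $h$. By \eqref{e-poly}, the mean of
$\Phi_z^*\omega_h$ over the sphere $|z|=L$ equals $\omega_h+L^2\eta$, where
$\eta(Y,\bar Y)=r^{-1}\sum c_{a\bar a}\ge0$. Spherical means descend to $M$
since $\rho$ is unitary. The mean of $\Phi_z^*\omega_0$ is cohomologous to
$\omega_0$ on $M$. Indeed, if $v_z$ is the real vector field generating
$s\mapsto\Phi_{sz}$, then
\[
\Phi_z^*\omega_0-\omega_0=d\int_0^1\Phi_{sz}^*(\iota_{v_z}\omega_0)\,ds,
\]
and the mean of this primitive descends as well. From $\omega_h\le C\omega_0$
we get $L^2\int_M\eta\wedge\omega_0^{n-1}\le C$ for all $L$. Thus
$c_{a\bar b}=0$, and positivity in \eqref{e-poly} forces $\ell_a=0$. So each
$\Phi_z$ is an isometry.

Now \eqref{e-Killing} gives $\p_kh_{a\bar l}=0$. Hence the functions
$h(X_a,\bar X_b)$ are constant and the $1$-forms $\xi_a=h(\cdot,\bar X_a)$ are
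holomorphic. After a constant change of frame we may assume that the $X_a$ are
$h$-unitary; then $\rho$ is again unitary. The form
$\sum\xi_a\wedge d\bar\xi_a$ descends to $M$. If $n\ge2$, Stokes' theorem
gives $\int_M\sum d\xi_a\wedge d\bar\xi_a\wedge\omega_0^{n-2}=0$, so the
$(2,0)$-forms $d\xi_a$ vanish; for $n=1$ they vanish trivially. Primitives of
the $\xi_a$ define a holomorphic map $u:\wt M\to\CC^r$ with
$u\circ\Phi_z=u+z$, whose fibres are orthogonal to $F$. With
$\wt N=u^{-1}(0)$, the map $(z,y)\mapsto\Phi_z(y)$ is the required isometry.
The group $\Gamma$ preserves $F$ and $F^\perp$, so it acts diagonally.

Finally, the means of $\Phi_z^*\omega_0$ over the balls $|z|\le L$ are \K
forms on $M$. They are uniformly positive and bounded in every $C^k$, because
the $\Phi_z$ are holomorphic isometries of $h$. A subsequential limit as
$L\to\infty$ is a \K form invariant under $\Gamma$ and all $\Phi_z$. Its
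restriction to $\{z\}\times\wt N$ does not depend on $z$, and we take it as
$\omega_N$.
\end{proof}

Let $\omega_F$ be the Euclidean form of $\CC^r$. Both $\omega_F$ and
$\omega_N$ descend to closed semi-positive forms on $M$, and
$\omega'=\omega_F+\omega_N$ is K\"ahler. So far $A$ could be zero. We now
compute its rank.

\begin{lma}\label{l-rank}
$r=m$.
\end{lma}
\begin{proof}
The form $\Ric(\omega')$ has rank at most $n-r$, so $r\le m$. Suppose $r<m$.
Then $\omega_F^m=0$. All classes below are nef, and so
\[
0<\kappa^\nu\cdot[\omega']^m
=\kappa^\nu\cdot[\omega_N]\cdot\sum_{i=0}^{m-1}[\omega']^i[\omega_F]^{m-1-i}
\le C\,\kappa^\nu\cdot[\omega_N]\cdot[\omega_0]^{m-1}.
\]
Consequently
\begin{equation}\label{e-positive}
\lim_{t\to\infty}\int_M\tr_{\omega_t}\omega_N\,d\mu_t
=m\,\frac{\kappa^\nu\cdot[\omega_N]\cdot[\omega_0]^{m-1}}
{\kappa^\nu\cdot[\omega_0]^m}>0.
\end{equation}
On the other hand, $\omega_N$ vanishes on the image of $A$, so
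$\tr_{g_j}\omega_N\to0$ almost everywhere. Given $\e>0$, fix $j$ such that
$Z=\{\tr_{g_j}\omega_N>\e\}$ has $\Omega$-measure less than $\e^2$. Outside
$Z$ we have $\omega_N\le\e g_j$. Using \eqref{e-L2} on $Z$, we obtain
\[
\int_M\tr_{\omega_t}\omega_N\,d\mu_t
\le\e\int_M\tr_{\omega_t}g_j\,d\mu_t+C\mu_t(Z)^{1/2}.
\]
By \eqref{e-trace} and $\mu_t\le C\Omega$, the upper limit of the right side
is at most $C\e$, with $C$ independent of $\e$. This contradicts
\eqref{e-positive}.
\end{proof}

It remains to show that the flat leaves close up. The argument follows the
strategy of Nadel \cite{Nad}, Wu-Zheng \cite{WZ} and Liu \cite{Liu}. The Ricci
curvature has no sign here, and we use the metrics $\omega_t$ in its place.

\begin{prop}\label{p-bundle}
Let $(M,\omega_0)$ be a compact \K manifold such that $K_M$ is nef of
numerical dimension $\nu=n-m$ and has positive degree on every rational curve.
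Suppose $\wt M$ is holomorphically isometric to $\CC^m\times\wt N$, with
$\Gamma=\pi_1(M)$ acting diagonally. Then a finite \'etale cover of $M$ is a
flat torus bundle over a manifold $N$ with universal cover $\wt N$ and $K_N$
ample. In particular, $K_M$ is semi-ample.
\end{prop}
\begin{proof}
Normalize the volume of $\omega_0=\omega_F+\omega_N$, and define $\theta$,
$\omega_t$, $f_t$, $\mu_t$ as in Section \ref{s-parallel}. Let $I$ be the Lie
group of holomorphic isometries of $\wt N$, and let $\Gamma_N$ be the image of
$\Gamma$ in $I$. The first two steps show that $\Gamma_N$ is discrete; there
we may assume $0<m<n$.

\emph{Step 1: $\Ric(\omega_N)<0$ on a non-empty open set $U\subset\wt N$.}
Let $\theta_1,\dots,\theta_\nu$ be the eigenvalues of $\theta$ along $\wt N$;
the other eigenvalues are zero. At a maximum point of $f_t$ we have $f_t\ge0$
and $0<\omega_t\le\omega_0+t\theta$. At that point, therefore,
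$\theta_i>-1/t$ and $\prod(1+t\theta_i)\ge V(t)\ge ct^\nu$. At a limit of
these points, $\theta_i\ge0$ and $\prod\theta_i\ge c>0$.

\emph{Step 2: $\Gamma_N$ is discrete.}
We use Auslander's theorem \cite[Theorem 8.24]{Rag}: if $\Gamma$ is a discrete
subgroup of a Lie group $G$, and $G_1$ is a closed connected solvable normal
subgroup, then the closure of the image of $\Gamma$ in $G/G_1$ has solvable
identity component. Take $G=(U(m)\ltimes\CC^m)\times I$ and $G_1=\CC^m$. Since
$U(m)$ is compact, this closure maps onto the closure of $\Gamma_N$ in $I$.
The latter therefore has a solvable Lie algebra. Suppose this algebra is not
zero. The last non-zero term of its derived series is an abelian algebra of
real holomorphic Killing fields on $\wt N$, normalized by $\Gamma_N$. Let
$v_i=Z_i+\bar Z_i$, $1\le i\le p$, be a basis, with $Z_i$ holomorphic.

The $v_i$ are linearly independent at some point of $U$. To see this, work
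near a point of $U$ where their rank is maximal, and suppose $v_1,\dots,v_l$
are a frame for their span. Any other $v_k$ is $\sum_{i\le l}u_iv_i$ with
smooth $u_i$, and $v_ju_i=0$ since the fields commute. Killing's equation for
$v_k$ is $\sum(du_i\otimes v_i^\flat+v_i^\flat\otimes du_i)=0$. Inserting
$v_j$ gives $\sum_i\la v_i,v_j\ra du_i=0$, so the $u_i$ are constant. A
Killing field vanishing on an open set is zero, hence $l=p$.

Since $v_i$ preserves the volume form, $\operatorname{div}Z_i$ is purely
imaginary, and
$\iota_{v_i}\Ric(\omega_N)=-\sqrt{-1}\,d(\operatorname{div}Z_i)$. The function
$\operatorname{div}Z_i$ is invariant under the flow of each $v_j$. So the real
span $W$ of the $v_i$ is isotropic for the $2$-form $\Ric(\omega_N)$. On $U$
this implies $W\cap JW=0$. Hence
\[
\Sigma=\p_{z^1}\wedge\dots\wedge\p_{z^m}\wedge Z_1\wedge\dots\wedge Z_p
\]
is not identically zero. Each element of $\Gamma$ multiplies $\Sigma$ by a
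constant. Thus $\Sigma$ is a holomorphic section of
$\Lambda^{m+p}T^{1,0}M\otimes L$ for a flat line bundle $L$. By the
$\p\bar\p$-lemma, $L$ has a Hermitian metric of zero curvature.

By \eqref{e-twisted}, the sum of any $m+p$ eigenvalues of $\Ric(\omega_t)$
with respect to $\omega_t$ is at most $(\tr_{\omega_t}\omega_0-m-p)/t$. The
Bochner formula, with norms induced by $\omega_t$, gives
\[
\Delta_{\omega_t}\log(|\Sigma|^2+\e)\ge
\frac{|\Sigma|^2}{|\Sigma|^2+\e}\cdot\frac{m+p-\tr_{\omega_t}\omega_0}{t}.
\]
Integrating and letting $\e\to0$, we get
$m+p\le\int\tr_{\omega_t}\omega_0\,d\mu_t$ for all $t$. Since $p\ge1$, this
contradicts \eqref{e-trace}.

\emph{Step 3: the bundle.}
Now $\Gamma_N$ acts properly discontinuously on $\wt N$. The image of
$\CC^m\times\{y\}$ in $M$ is closed, so its stabilizer acts cocompactly on it.
The kernel of $\Gamma\to\Gamma_N$ has finite index in this stabilizer. By
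Bieberbach's theorem, the translations in the kernel form a lattice
$\Lambda\subset\CC^m$, which is normal in $\Gamma$. The rotational parts of
the elements of $\Gamma$ preserve $\Lambda$, so they form a finite group.

Let $\Gamma'$ be the subgroup of finite index acting on $\CC^m$ by
translations. Its image in $T=\CC^m/\Lambda$ is a finitely generated abelian
group. After passing to a subgroup of finite index containing $\Lambda$, we
may assume that this image is torsion-free. An element of
$\Gamma'/\Lambda\subset\Gamma_N$ that fixes a point of $\wt N$ has finite
order. It then acts trivially on $T$ and fixes a point of
$T\times\wt N=\wt M/\Lambda$, so it is the identity. Thus
$N=\wt N/(\Gamma'/\Lambda)$ is a compact \K manifold, and
$\pi:M'=\wt M/\Gamma'\to N$ is a flat torus bundle with $K_{M'}=\pi^*K_N$.

\emph{Step 4: ampleness.}
Let $\omega$ be a \K form on $M'$ in the class $\kappa+\e[\omega_0]$. Then
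$\pi_*(\omega\wedge\omega_F^m)$ is a \K form in a fixed positive multiple of
$2\pi c_1(K_N)+\e[\omega_N]$. So $K_N$ is nef, and $K_N^\nu>0$ because
$\kappa^\nu\ne0$. A rational curve in $N$ lifts to $\wt N$, hence to $M'$, so
$K_N$ has positive degree on it. By (F2), $K_N$ is ample. Then $K_{M'}$ is
semi-ample, and so is $K_M$, by taking norms of sections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main} {\bf(b)}]
By Lemma \ref{l-conf}, the metric $e^{-\phi}h$ has $H\le0$. Lemmas
\ref{l-split} and \ref{l-rank} give the isometric splitting. By Lemma
\ref{l-rational}, Proposition \ref{p-bundle} applies to $(M,\omega')$ and
gives the remaining assertions.
\end{proof}

\section{The case $\a>0$}\label{s-alpha}

For $\a>0$, the Ricci term in \eqref{e-main} produces an error of order $1/t$
in the integral identity, and the proof of Lemma \ref{l-key} no longer works.
Instead we apply {\bf(b)} to the fibres of the canonical fibration. Flat
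fibres were used in the \K case in \cite{HLWZ}, where they lead to a local
splitting of $h$. Here $h$ need not split (Remark \ref{r-example}), and we
compare it with an auxiliary \K metric $\omega_0$.

\begin{proof}[Proof of Theorem \ref{t-main} {\bf(c)}]
If $m=0$, use (F2) and Lemma \ref{l-rational}. Assume $m\ge1$. By hypothesis
there is a holomorphic map $\pi:M\to Y$ with connected fibres onto a
projective variety of dimension $\nu$, such that $\kappa$ contains a multiple
$\theta$ of the pullback of a Fubini-Study form. Let $\hat h$ be the metric
given by Lemma \ref{l-conf} for this $\theta$. Let $Y^\circ$ be a smooth dense
Zariski open set over which $\pi$ is a submersion. Put
$M^\circ=\pi^{-1}(Y^\circ)$, and let $F=\ker d\pi$ on $M^\circ$.

\emph{Step 1: the fibres.}
Let $P$ be a fibre in $M^\circ$. For $X$ tangent to $P$ we have
$\theta(X,\bar X)=0$, and the Gauss equation gives
\begin{equation}\label{e-Gauss}
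R^P(X)=\hat R(X)-|(\hat\nabla_XX)^\perp|^2\le-|(\hat\nabla_XX)^\perp|^2.
\end{equation}
Since $c_1(P)=0$ in real cohomology, part {\bf(b)} shows that $\hat h|_P$ is a
flat \K metric. Then \eqref{e-Gauss} shows that $\hat\nabla_XX=0$ for every
local vector field $X$ on $P$ that is parallel for $\hat h|_P$.

Let $g_F$ be the metric on $F$ whose restriction to each $P$ is the flat \K
metric in the class $[\omega_0|_P]$. On a torus covering $P$, it is the mean
of $\omega_0|_P$ under translations, while $\hat h|_P$ is translation
invariant. As $\omega_0$ and $\hat h$ are uniformly equivalent on $M$, we get
\begin{equation}\label{e-uniform}
C^{-1}\hat h|_F\le g_F\le C\hat h|_F\qquad\text{on all of }M^\circ.
\end{equation}

\emph{Step 2: the periods are constant.}
Over a small ball $U\subset Y^\circ$, pass to the finite cover of
$\pi^{-1}(U)$ given by the translation subgroup of $\pi_1(P)$. This is a
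family of complex tori. We write it as the quotient of $\CC^m\times U$, with
fibre coordinates $z^a$, by a lattice of holomorphic period vectors
$v:U\to\CC^m$. We may assume that $m$ of the periods are the standard basis.

Let $w$ be one of the coordinates on $U$. Let $W=\p_w+y^c\p_c$ be the lift of
$\p_w$ that is $\hat h$-orthogonal to the fibres, so that
$\hat h_{w\bar b}+y^c\hat h_{c\bar b}=0$. Its invariance under a period $v$
means that $y(z+v)=y(z)+\p_wv$. On a fixed fibre, the functions $\p_ay^c$ and
$\p_{\bar a}y^c$ are therefore periodic. Their mean values $\ell^c_a$ and
$\xi^c_{\bar a}$ satisfy
\begin{equation}\label{e-period}
\p_wv^c=\ell^c_av^a+\xi^c_{\bar a}\bar v^a\qquad\text{for every period }v.
\end{equation}
The constant tensor $\xi$ represents the Kodaira-Spencer class $[\bar\p W]$.
It has two opposite symmetries.

First, Step 1 gives $\p_a\hat h_{b\bar w}+\p_b\hat h_{a\bar w}=0$, and
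$\hat h_{c\bar b}$ is constant on the fibre. Hence
$\hat h_{c\bar b}\p_{\bar a}y^c=-\p_{\bar a}\hat h_{w\bar b}$ is skew in
$a,b$, and so is $\hat h_{c\bar b}\xi^c_{\bar a}$. Second, since $\omega_0$ is
closed, the contraction of $\bar\p W$ with $\omega_0$ equals
$\bar\p(\iota_W\omega_0)$ up to sign. So the contraction of $\xi$ with $g_F$
is a constant $(0,2)$-form on the torus with zero Dolbeault class. It
vanishes, which means that $(g_F)_{c\bar b}\xi^c_{\bar a}$ is symmetric in
$a,b$.

In a $g_F$-unitary basis in which $\hat h$ has diagonal entries $x_a>0$, these
two facts give $(x_a+x_b)\xi^b_{\bar a}=0$. So $\xi=0$. Applying
\eqref{e-period} to the standard basis gives $\ell=0$. Thus all periods are
constant, and our family is a product $T\times U$.

The class of $\omega_0$ on the fibres of $T\times U$ is constant, so $g_F$ is
constant too. We conclude that $(F,g_F)$ is flat on $M^\circ$, and that the
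translation lattices of the fibres form a parallel family of lattices in $F$.
The holonomy group preserves a metric and a lattice, so it is finite.

\emph{Step 3: extension to $M$.}
Near a general point of a divisorial component of $M\setminus M^\circ$, write
this component as $\{\zeta=0\}$ for a coordinate $\zeta$. Let $X\ne0$ be a
multivalued parallel section of $F$ that is an eigenvector of the local
monodromy, with eigenvalue $e^{2\pi\sqrt{-1}c}$ and $0\le c<1$. By
\eqref{e-uniform}, $|X|_{\hat h}$ lies between two positive constants. The
vector field $\zeta^{-c}X$ is single valued, holomorphic and
$O(|\zeta|^{-c})$, so it extends across $\zeta=0$. Hence
$|X|_{\hat h}=O(|\zeta|^c)$, which forces $c=0$.

Loops around such components normally generate the kernel of the surjection
$\pi_1(M^\circ)\to\pi_1(M)$. So the holonomy factors through $\pi_1(M)$.
Replacing $M$ by a finite \'etale cover, we obtain a parallel unitary frame
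$X_1,\dots,X_m$ of $F$ on $M^\circ$. By \eqref{e-uniform}, these commuting
holomorphic vector fields extend to $M$ and are linearly independent at every
point. They generate an action of $\CC^m$. By Step 2, some lattice acts
trivially on an open set, hence on $M$. So a compact complex torus acts on
$M$.

Average $\omega_0$ over this torus to get an invariant \K metric $g$. The
$(1,0)$-forms $g(\cdot,\bar X_a)$ are closed by Cartan's formula, hence
holomorphic. The functions $g(X_b,\bar X_a)$ are then holomorphic, hence
constant. As in the proof of Lemma \ref{l-split}, primitives of these forms
identify $(\wt M,g)$ with a product $\CC^m\times\wt N$ on which $\pi_1(M)$
acts diagonally. Proposition \ref{p-bundle} and Lemma \ref{l-rational} finish
the proof.
\end{proof}

\begin{rem}\label{r-example}
Let $E$ be an elliptic curve, let $(C,g_C)$ be a compact curve with
$\Ric(g_C)=-g_C$, and let $u$ be a non-constant smooth function on $C$. On
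$E\times E\times C$ take $h=e^u|dz^1|^2+|dz^2|^2+g_C$. The tangent bundle is
an orthogonal sum of line bundles with curvatures $-\ddb u$, $0$ and $-g_C$.
Given $\a>0$, we have $\mathcal C_{\a,1}\le0$ if $u$ is small in $C^2$. No
conformal multiple of $h$ is flat on the vertical tangent bundle. So the
isometric splitting in {\bf(b)} does not extend to $\a>0$.
\end{rem}

\section{Quasi-negative mixed curvature}\label{s-quasi}

Here we prove {\bf(d)} without any abundance hypothesis. We follow Wan
\cite[Section 4]{Wan}. The one change is that the Hermitian metric is
multiplied by a conformal factor depending on the unknown function. The next
lemma records two of Wan's computations in the form we need.

\begin{lma}\label{l-Wan}
Let $h$ be any Hermitian metric on $M$, and let $n\ge2$.
\begin{enumerate}
\item[(i)] Let $\omega\ge0$ be a closed $(1,1)$-form of rank $n-1$ at a point,
with kernel spanned by $X$. Then the Ricci form of the volume form
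$\omega_h\wedge\omega^{n-1}$ satisfies
$\Ric(\omega_h\wedge\omega^{n-1})(X,\bar X)\le|X|_h^{-2}R(X)$.
\item[(ii)] Let $g$ be a \K metric with form $\omega$, and let $u=\tr_gh$.
Then
\[
\int_M\left(|S|^2+\la\ddb\log u,h\ra_g\right)\omega^n\ge0.
\]
\end{enumerate}
\end{lma}
\begin{proof}
(i) Choose coordinates in which, at the point, $X=\p_1$,
$\omega=\operatorname{diag}(0,1,\dots,1)$ and $h_{1\bar j}=0$ for $j\ge2$.
Since $\omega$ is closed, a quadratic change of coordinates gives
$\p_k\omega_{i\bar j}=0$ there for $j\ge2$. Also
$\p_1\omega_{i\bar1}=\p_i\omega_{1\bar1}=0$, because $\omega_{1\bar1}$ has a
minimum. The density $G$ of $\omega_h\wedge\omega^{n-1}$ thus satisfies
\[
\p_1\p_{\bar1}\log G=\p_1\p_{\bar1}\log h_{1\bar1}
+\sum_{j\ge2}\Big(\p_j\p_{\bar j}\omega_{1\bar1}
+\frac{h_{j\bar j}}{h_{1\bar1}}\p_1\p_{\bar1}\omega_{1\bar1}\Big),
\]
where we used $\p_1\p_{\bar1}\omega_{j\bar j}=\p_j\p_{\bar j}\omega_{1\bar1}$.
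The sum is non-negative at a minimum of $\omega_{1\bar1}$. The first term is
at least $-|X|_h^{-2}R(X)$, as curvature decreases in subbundles.

(ii) Put $\delta_i=g^{k\bar l}\nabla_kh_{i\bar l}$. The form $\sigma$ in the
proof of Lemma \ref{l-identity} equals $\frac12(\p u+\delta)$, and
$|\sigma|_g^2\le u|S|^2$ by the Cauchy-Schwarz inequality. Integration by
parts gives
\[
\int_M\la\ddb\log u,h\ra_g\,\omega^n
=-\int_M\frac{\operatorname{Re}\la\p u,\delta\ra_g}{u}\,\omega^n
\ge-\int_M\frac{|\sigma|_g^2}{u}\,\omega^n.\qedhere
\]
\end{proof}

We also use the existence theorem for the $(n-1)$-Hessian equation, as quoted
in the proof of \cite[Lemma 4.3]{Wan}. Given a \K form $\chi$, a Hermitian
metric $h$, a volume form $\Omega'$ and $c>0$, the equation
\[
\omega_h\wedge(\chi+\ddb\psi)^{n-1}=e^{c\psi}\Omega'
\]
has a unique smooth solution with $\chi+\ddb\psi$ in the G\aa rding cone of
order $n-1$ of $h$. The solution depends smoothly on the data. (Scaling
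reduces $c$ to $1$.)

\begin{proof}[Proof of Theorem \ref{t-main} {\bf(d)}]
By {\bf(a)}, (F2) and Lemma \ref{l-rational}, it is enough to show
$\kappa^n>0$. For $n=1$ this follows by integrating \eqref{e-main}, so let
$n\ge2$. Take $\omega_0,\Omega,\theta$ as in Section \ref{s-parallel}, and let
$h_0$ be the metric given by Lemma \ref{l-conf} for $\theta$. For any \K form
$\eta$, the class $\kappa+[\eta]$ is K\"ahler, so we can solve
\begin{equation}\label{e-Hessian}
\omega=\theta+\eta+\ddb\varphi,\qquad
\omega_{h_0}\wedge\omega^{n-1}=e^{(1+\a)\varphi}\Omega.
\end{equation}
Put $\hat h=e^{-\a\varphi}h_0$. Then
$\omega_{\hat h}\wedge\omega^{n-1}=e^\varphi\Omega$ has Ricci form
$\eta-\omega$, and Lemma \ref{l-conf} gives
\begin{equation}\label{e-hat}
\hat R(X)\le|X|_{\hat h}^2\left(\a(\omega-\eta)(X,\bar X)+\lambda|X|_h^2\right).
\end{equation}

We claim that $\omega>0$. This holds for at least one $\eta$: take
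$\omega=L\omega_0$ with $L$ large, and define $\varphi$ and $\eta$ by
\eqref{e-Hessian}. The set of \K forms is convex. So if the claim fails, then
for some $\eta$ the form $\omega$ is semi-positive and has a null vector
$X\ne0$. Its rank there is $n-1$ by \eqref{e-Hessian}. Lemma \ref{l-Wan}(i)
and \eqref{e-hat} give $\eta(X,\bar X)\le-\a\eta(X,\bar X)$, which is absurd.

Now take $\eta=\e\omega_0$ with $0<\e\le1$. Let $g$ be the metric of $\omega$,
and put $u=\tr_g\hat h$. Then $u\,\omega^n=ne^\varphi\Omega$, and so
$\Ric(g)=\eta-\omega+\ddb\log u$. Lemmas \ref{l-identity} and
\ref{l-Wan}(ii), applied to $\hat h$, give
\[
\int_M\hat Q(g^{-1},g^{-1})\,\omega^n\le\int_Mu\,\omega^n.
\]
By \eqref{e-average} and \eqref{e-hat},
$2\hat Q(g^{-1},g^{-1})\ge u\left(|\lambda|\tr_gh-(n+1)\a\right)$. Hence
\[
\int_M|\lambda|\,(\tr_gh)\,e^f\Omega\le2+(n+1)\a,\qquad
f:=\varphi-\log\int_Me^\varphi\Omega\in\cP.
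\]
Fix a ball on which $|\lambda|$ has a positive lower bound. Since $\cP$ is
bounded in $L^1$, Chebyshev's inequality gives $f\ge-C$ and $\tr_gh\le C$ on
at least half of this ball, with $C$ independent of $\e$. On that set
$\omega\ge C^{-1}\omega_h$. Thus $(\kappa+\e[\omega_0])^n\ge c>0$ for all
$\e$, and $\kappa^n>0$.
\end{proof}

\section{Applications}\label{s-appl}

For a \K metric with $H\le0$, let $r^-_{\rm tf}$ be the maximum over $x\in M$
of the codimension of $\{X\in T^{1,0}_xM:R(X,\cdot,\cdot,\cdot)=0\}$. The
following statement is the conjecture that ends the introduction of
\cite{HLWZ}.

\begin{cor}\label{c-HLWZ}
Let $h$ be a \K metric with $H\le0$ on a compact manifold $M^n$. Then $K_M$ is
semi-ample and $\kod(M)=r^-_{\rm tf}$. If $r^-_{\rm tf}=n$, then $K_M$ is
ample. If $M$ is projective, then its nef dimension also equals
$r^-_{\rm tf}$.
\end{cor}
\begin{proof}
The flat factor in Theorem \ref{t-main} {\bf(b)} gives $r^-_{\rm tf}\le\nu$.
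The Ricci form has rank at most $r^-_{\rm tf}$, so $\nu\le r^-_{\rm tf}$.
Since $K_M$ is semi-ample, its Kodaira dimension, and its nef dimension in the
projective case, are equal to $\nu$. If $\nu=n$, the torus is a point.
\end{proof}

In particular, ampleness does not require strict negativity at any point.

\begin{cor}
Let $M$ be a compact \K manifold with a Hermitian metric $h$ such that
$H\le0$. Then $K_M$ is ample if and only if $\Ric(h)$ is non-degenerate at
some point. This is the case if $M$ has non-zero Euler characteristic, or if
$\pi_1(M)$ has no infinite abelian normal subgroup.
\end{cor}
\begin{proof}
If $K_M$ is ample, then $\int_M\Ric(h)^n\ne0$. If not, then $m\ge1$ in Theorem
\ref{t-main} {\bf(b)}. In that case $\Ric(h)$ vanishes on the flat factor, the
Euler characteristic is zero, and $\pi_1(M)$ contains the normal subgroup
$\Lambda\cong\mathbb Z^{2m}$ from the proof of Proposition \ref{p-bundle}.
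\end{proof}

We end with the classification. It is the only result in this paper that
depends on \cite{OAI2}.

\begin{cor}\label{c-class}
Granting \eqref{e-abundance}, the following are equivalent for a compact \K
manifold $M$.
\begin{enumerate}
\item[(i)] A finite \'etale cover of $M$ has a Hermitian metric satisfying
\eqref{e-main} for some $\a\ge0$, $\b>0$, $\phi$ and $\lambda\le0$.
\item[(ii)] A finite \'etale cover of $M$ is a flat torus bundle over a
projective manifold with ample canonical bundle.
\item[(iii)] A finite \'etale cover of $M$ has a \K metric with
$\mathcal C_{\a,1}\le0$ for all large $\a$.
\end{enumerate}
In particular, {\rm(ii)} holds if $M$ has a \K metric with $\Ric^+\le0$, or
with $\Ric_k\le0$ for some $1\le k<n$.
\end{cor}
\begin{proof}
Theorem \ref{t-main} and \eqref{e-abundance} show that (i) implies (ii), and
(iii) clearly implies (i). Assume (ii). The product of a flat metric on $T$
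and the K\"ahler-Einstein metric $g_N=-\Ric(g_N)$ descends to the bundle. Let
$H_0\ge0$ be an upper bound for the holomorphic sectional curvature of $g_N$.
If $X'$ is the component of $X$ along $N$, then
$\mathcal C_{\a,1}(X)\le(H_0-\a)|X'|^2$. This proves (iii). For the last
assertion, $\Ric^+=\mathcal C_{1,1}$, and $\Ric_k\le0$ implies
$\mathcal C_{k-1,n-k}\le0$ by \cite[Lemma 2.2]{CLT}.
\end{proof}

\end{document}
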